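\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\defn}[1]{\textbf{\textit{#1}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AF}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_q}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cG}{\mathscr{G}}
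\newcommand{\cK}{\mathscr{K}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\Conf}{\mathsf{Conf}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\reg}{reg}

\title{Lyndon words, braid homology, and averages of exponential sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Patterson conjectured that the complete exponential sums of a polynomial of degree $n$, added over all moduli up to $X$, are asymptotic to a constant multiple of $X^{1+1/n}$. We prove an analogue over $\FF_q[t]$ for the monomials $Ax^n$ of every prime degree, with a power-saving error term, when $q$ is large in terms of $n$. For arbitrary $n$ we obtain an expansion of the same kind with exponent $1+1/p$, where $p$ is the least prime factor of $n$. We do not evaluate the coefficients of the main term.

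The sums are traces of Frobenius on the homology of coloured configuration spaces. Filtering a quantum shuffle algebra by Lyndon words, we show that this homology is periodic in a linear range. The periodicity operators add a cluster of points at a tangential basepoint at infinity. They are therefore compatible with Frobenius, and yield an approximate linear recurrence for the sums.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $\phi\in\ZZ[x]$ have degree $n\ge 3$. Weil's bound shows that the complete sum $\sum_{x \bmod c}\exp(2\pi i\,\phi(x)/c)$ is usually of size at most about $c^{1/2}$, and one may ask how much more cancellation occurs when $c$ varies. On the basis of extensive computations, Patterson \cite{Pat03} conjectured that
\begin{equation}\label{eq:patterson}
\sum_{c\le X}\ \sum_{x\bmod c}\exp\bigl(2\pi i\,\phi(x)/c\bigr)\sim k(\phi)\,X^{1+1/n}
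\end{equation}
for some constant $k(\phi)$, apart from polynomials with a symmetry $\phi(a-x)=\phi(x)$; see also \cite[Conjecture 1.1]{Her}. This is a different problem from his conjecture on Gauss sums at prime arguments. The results known to us are of the following kinds.
\begin{itemize}
\item In degree three, the sums are related to cubic metaplectic forms. This gives the case $\phi=Ax^3$ (see \cite{Pat05}), and first moments for other cubics, in work of Livn\'e--Patterson \cite{LP}, Louvel \cite{Lou}, and the recent preprint \cite{Cub}.
\item In degree four, Herman \cite{Her} treated an analogue over a number field, again using metaplectic forms.
\item For prime $n\ge5$ we know of no case of \eqref{eq:patterson} over any global field, even for $\phi=x^n$.
\end{itemize}

The difficulty is already visible for monomials. Modulo a prime, the sum for $x^n$ splits into Gauss sums, one for each nontrivial character of order dividing $n$. Modulo a squarefree $c$, it becomes a sum over all ways of assigning such a character, or \emph{colour}, to each prime factor. Kubota's theory of Eisenstein series handles the terms that use one colour. But primes of different colours interact through power residue symbols, and for $n\ge5$ these interactions prevent a reduction to Kubota's series.

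In this paper we control the interactions over $\FF_q[t]$ by a topological method. The outcome can be summarized as follows:
\begin{quote}
\textbf{Only clusters of a single colour can be repeated often enough to affect the exponent.}
\end{quote}

\subsection{Averages of monomial exponential sums}
Let $R=\FF_q[t]$, and fix a nontrivial additive character $\psi$ of $\FF_q$. For $z\in\FF_q(t)$, let $\res z$ be the coefficient of $t^{-1}$ in its expansion at infinity, and put $e(z)=\psi(\res z)$. For $A\in R$ and monic $c$, set
\[
S(A,c):=\sum_{x\in R/c}e(Ax^n/c),\qquad T_A(N):=\sum_{\substack{c\text{ monic}\\ \deg c=N}}S(A,c).
\]
Here $q^N$ plays the role of $X$, and Weil's bound gives $T_A(N)\ll q^{(3/2+\epsilon)N}$. In Section~\ref{sec:average} we prove the following.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $p$ be its least prime factor. Let $q\ge(8n)^{p^5}$ be a prime power coprime to $n$, let $f$ be the order of $q$ modulo $p$, and put $r=(p-1)/f$. For every nonzero $A\in R$ there are polynomials $P_0,\dots,P_{nf-1}$ with complex coefficients, of degree less than $r$, such that
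\[
T_A(N)=P_{N\bmod nf}(N)\,q^{(1+1/p)N}+O\bigl(q^{(1+1/p-1/p^3)N}\bigr).
\]
The implied constant depends on $n$, $q$ and $A$.
\end{theorem}

Suppose that $n$ is prime. The closest analogue of $\ZZ$ is the case in which $q$ is a primitive root modulo $n$, since adjoining the $n$th roots of unity then gives an extension of degree $n-1$. In this case $r=1$, and the theorem reads
\[
T_A(N)=k_N(A)\,q^{(1+1/n)N}+O\bigl(q^{(1+1/n-1/n^3)N}\bigr)
\]
with $k_N(A)$ periodic in $N$. This is the function field form of \eqref{eq:patterson} for $\phi=Ax^n$. For other $q$, a power of $N=\log_qX$ may appear.

\subsection{Lyndon words and braid homology}
The term of $T_A(N)$ with $N_\chi$ roots of each colour $\chi$ is governed by a rank one local system on a coloured configuration space. Ellenberg--Tran--Westerland \cite{ETW} identified the homology of such local systems with the cohomology of a quantum shuffle algebra. In Section~\ref{sec:lyndon}, we degenerate this algebra to a twisted tensor product with one factor for each Lyndon word in the colours. A word of length $m$ contributes at most one polynomial generator to the cohomology, and that generator involves at least $mp$ points. The generators with the fewest points therefore come from single letters.

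In Section~\ref{sec:conf} we deduce that adding $n$ points of one colour of order $p$ induces an isomorphism on homology in a range that grows linearly with the number of points of that colour. The range is unchanged if the plane is punctured, which allows us to treat all numerators $A$ and all moduli $c$.

\subsection{Adding points at infinity}
To turn this periodicity into a statement about the sheaves of Section~\ref{sec:traces}, we need to know how it interacts with Frobenius. Placing two configurations side by side is not a morphism of varieties. In Section~\ref{sec:infinity}, we obtain the same map on homology by specializing at a tangential basepoint at infinity, in the sense of Deligne \cite{Del89}. This is a regularized pullback as in Dupont--Panzer--Pym \cite[\S7]{DPP}, and we give the $\ell$-adic construction that we need directly. The resulting operators commute with each other, and with Frobenius up to explicit scalars.

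\subsection{Open questions and relations to other works}

\subsubsection{What is not proved}
Theorem~\ref{thm:main} concerns monomials only. Lower-order terms in $\phi$ produce wildly ramified sheaves, to which our comparison with topology does not apply. The bound on $q$ comes from crude estimates for Betti numbers. Finally, we do not evaluate the polynomials $P_i$, and we do not prove that they are nonzero. The exponent $1+1/p$ is, however, attained by the terms of a single colour; see Remark~\ref{rem:sharp}.

\subsubsection{Homological vanishing and stability}
The closest work in method is that of Ma \cite{Ma1,Ma2}, following Ellenberg--Shusterman \cite{ES}. Ma extrapolates vanishing and stability lines for braid homology from information about finitely many points. In \cite{Ma1} he obtains upper bounds for sums of Gauss sums over primes, using the fact that the centre of the braid group usually acts by a nontrivial scalar. In our situation, for $n\ge3$, the centre acts trivially on some colourings of every size $N\ge 2$. The Lyndon filtration replaces this input, and also gives the periodicity needed for a main term.

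\subsubsection{Sources of the techniques}
Lyndon bases go back to Radford \cite{Rad} for ordinary shuffles, and to Kharchenko, Rosso and Leclerc in the quantum setting; see \cite{Kha,Lec}. Filtrations of this kind were used to study the cohomology of finite-dimensional Hopf algebras by Mastnak--Pevtsova--Schauenburg--Witherspoon \cite{MPSW}, and the cohomology of twisted tensor products is described in \cite{BO}. Frobenius equivariance of stabilization maps for Hurwitz spaces was proved by logarithmic methods in \cite{EL}. For a single colour, the underlying Dirichlet series is the one studied by Hoffstein \cite{Hof}.

\subsection*{Conventions and notation}
Throughout, $n\ge2$ is fixed and $p$ is its least prime factor; thus $p$ is \emph{not} the characteristic. We put $|c|=q^{\deg c}$ and
\[
\gamma:=\frac2p-\frac2{p+1}=\frac{2}{p(p+1)},\qquad C:=n^p+n+1.
\]
We fix a prime $\ell\nmid q$ and identify $\overline{\mathbb{Q}}_\ell$ with $\CC$. The \'etale cohomology of a variety over $\FF_q$ is taken over $\Fbar$, and $F$ denotes the geometric Frobenius. For a set $I$ of colours and $\bN\in\NN^I$, we write $N=\sum_aN_a$, and $\be_a$ denotes a standard basis vector. A group indexed by a vector with a negative entry is zero.

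\section{Lyndon words and the cohomology of shuffle algebras}\label{sec:lyndon}

In this section we prove an algebraic periodicity theorem. We fix a set $I$ of fewer than $n$ colours, and complex $n$th roots of unity $\omega_{ab}$ for $a,b\in I$, with $\omega_{aa}\ne1$ for all $a$. Note that a nontrivial $n$th root of unity has order at least $p$.

\begin{definition}
A colour $a$ is \defn{critical} if $\omega_{aa}$ has order $p$. For $\bN\in\NN^I$, we denote by $N'$ the sum of $N_b$ over the colours $b$ that are not critical.
\end{definition}

\subsection{Shuffle algebras}
The \defn{quantum shuffle algebra} $\fA$ has a basis consisting of the words in $I$. The product $w\star w'$ is a sum over the shuffles of $w$ and $w'$. A shuffle is weighted by one factor $\omega_{ab}$ for each pair consisting of a letter $a$ of $w$ and a letter $b$ of $w'$ that is placed before it.

The algebra $\fA$ is graded by $\NN^I$. Its reduced bar complex has a basis of symbols $[w_1|\cdots|w_j]$ with nonempty words $w_i$. The graded dual is the \defn{cobar complex}, a differential graded algebra under concatenation. We write
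\[
E^j_\bN:=\Ext^{j,\bN}_\fA(\CC,\CC)
\]
for its cohomology.

\begin{example}[One colour]\label{ex:one}
With one colour and parameter $\omega$, we get the divided power algebra $\Gamma(\omega)$, with product
\[
x^{(k)}x^{(l)}=\binom{k+l}{k}_{\!\omega}x^{(k+l)}.
\]
Here we also allow $\omega=1$. Then $\Gamma(\omega)$ is a polynomial ring, and its cohomology has a basis $1,\xi$ with $\xi\in\Ext^{1,1}$. If $\omega$ has order $o>1$, the $q$-Lucas theorem gives $\Gamma(\omega)\cong\CC[x]/(x^o)\otimes\CC[x^{(o)}]$. The cohomology is then a free module over a polynomial ring $\CC[y]$, with basis $1,\xi,\xi',\xi\xi'$, where
\[
y\in\Ext^{2,o},\qquad \xi\in\Ext^{1,1},\qquad \xi'\in\Ext^{1,o}.
\]
\end{example}

Let $a$ be a critical colour. In degrees that are multiples of $\be_a$, the cobar complex of $\fA$ is that of $\Gamma(\omega_{aa})$. Hence $E^\bullet_{n\be_a}$ has dimension two, with one line in each of the degrees $2n/p$ and $2n/p-1$. The first is spanned by
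\[
\theta_a:=y^{n/p}\in E^{2n/p}_{n\be_a}.
\]

\subsection{The Lyndon filtration}
Choose a total order on $I$, and order words lexicographically. A \defn{Lyndon word} is a nonempty word that is smaller than all of its nonempty proper suffixes. Every word $w$ is uniquely a non-increasing concatenation of Lyndon words. Let $k_u(w)$ be the number of times that $u$ occurs in this factorization, and define $w\vee w'$ by
\[
k_u(w\vee w')=k_u(w)+k_u(w').
\]
This makes the set of words into the free commutative monoid on the Lyndon words.

We use Radford's theorem \cite{Rad}, in the form of \cite[Theorem 6.1]{Reu}: \emph{the ordinary shuffle product of the Lyndon factors of $w$ equals $\bigl(\prod_uk_u(w)!\bigr)\,w$ plus a non-negative combination of smaller words.} For words $u,u'$, let $\omega_{u,u'}$ be the product of $\omega_{ab}$ over all pairs of a letter $a$ of $u$ and a letter $b$ of $u'$. Put $\omega_u=\omega_{u,u}$ and
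\[
\varepsilon(w,w'):=\prod_{u<u'}\omega_{u,u'}^{\,k_u(w)k_{u'}(w')},
\]
the product being over Lyndon words. The function $\varepsilon$ is bimultiplicative for $\vee$.

\begin{lemma}\label{lem:leading}
The following statements hold.
\begin{enumerate}
\item Modulo words smaller than $w\vee w'$, we have
\[
w\star w'\equiv\varepsilon(w,w')\prod_u\binom{k_u(w)+k_u(w')}{k_u(w)}_{\!\omega_u}\ w\vee w'.
\]
\item If $w_1<w$ have the same length, then $w_1\vee w'<w\vee w'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Radford's theorem to $w$, $w'$ and $w\vee w'$. Since all coefficients are non-negative, every shuffle of $w$ and $w'$ gives a word that is at most $w\vee w'$, and at most $\prod_u\binom{k_u(w)+k_u(w')}{k_u(w)}$ shuffles give $w\vee w'$ itself. There are exactly this many shuffles that keep the Lyndon factors intact and arrange them in non-increasing order. So there are no others, and adding up their weights gives (1).

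For (2), take a shuffle of $w_1$ and $w'$ that gives $w_1\vee w'$, and apply the same permutation to $w$ and $w'$. The result is strictly larger than $w_1\vee w'$, and is at most $w\vee w'$.
\end{proof}

Define the \defn{level} of $[w_1|\cdots|w_j]$ to be $w_1\vee\cdots\vee w_j$. By Lemma~\ref{lem:leading}, the bar differential does not increase the level. We thus get a finite filtration of the bar and cobar complexes in each degree $\bN$. The associated graded complexes are those of the algebra $\gr\fA$ whose product is the right-hand side of Lemma~\ref{lem:leading}(1). This is the tensor product $\bigotimes_u\Gamma(\omega_u)$, with multiplication twisted by $\varepsilon$.

Rescaling $[w_1|\cdots|w_j]$ by $\prod_{i<i'}\varepsilon(w_i,w_{i'})$ removes the twist from the differential. It changes the concatenation of two cochains by a nonzero scalar that depends only on their levels. The K\"unneth formula therefore gives
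\begin{equation}\label{eq:kunneth}
\Ext_{\gr\fA}(\CC,\CC)\cong\bigotimes_{u\text{ Lyndon}}\Ext_{\Gamma(\omega_u)}(\CC,\CC),
\end{equation}
compatibly with products up to such scalars. We write $\xi_u,\xi'_u,y_u$ for the classes of Example~\ref{ex:one} in the factor indexed by $u$.

\subsection{Periodicity}
Let $a$ be a critical colour. Define a linear function on $\NN^I$ by
\begin{equation}\label{eq:lambda}
\lambda_a(\bN):=\frac{2N}{p}-\gamma\,(N'+N_a).
\end{equation}
Thus a letter has weight $2/p$ if it is critical and different from $a$, and weight $2/(p+1)$ otherwise. Every letter has weight at least $1/p$.

Choose a cocycle representing $\theta_a$. Let $K^j_\bN$ be the cohomology of the cone of right multiplication by this cocycle, indexed so that there is an exact sequence
\begin{equation}\label{eq:les}
K^{j-1}_\bN\longrightarrow E^{j-2n/p}_{\bN-n\be_a}\xrightarrow{\ \theta_a\ }E^j_\bN\longrightarrow K^j_\bN.
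\end{equation}

\begin{theorem}\label{thm:algebra}
We have $K^j_\bN=0$ whenever $j>\lambda_a(\bN)+C-1$.
\end{theorem}

\begin{proof}
The chosen cocycle is homogeneous of level $a^n$. By Lemma~\ref{lem:leading}(2), the level filtration therefore passes to the cone. On the associated graded, the map induced in cohomology is multiplication by $y_a^{n/p}$ on \eqref{eq:kunneth}, up to nonzero scalars, and this is injective. Hence $K^j_\bN$ is a subquotient of the span of the monomials of degree $(j,\bN)$ in the classes $\xi_u,\xi'_u,y_u$ in which each $\xi_u$ and $\xi'_u$ occurs at most once, and $y_a$ occurs fewer than $n/p$ times.

The quantity $j-\lambda_a(\bN)$ is additive in such a monomial, so we bound the contribution of each generator. The classes $y_u$ and $\xi'_u$ exist only when $\omega_u$ has order $o_u>1$, and then $o_u\ge p$. Both have weight $o_u\lambda_a(u)$, where $\lambda_a(u)$ is the weight of the word $u$.
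\begin{itemize}
\item If $u$ has length at least two, then $\lambda_a(u)\ge2/p$. So $y_u$ contributes $2-o_u\lambda_a(u)\le0$.
\item If $u=b\ne a$ is a letter, then either $o_b=p$ and $\lambda_a(b)=2/p$, or $o_b\ge p+1$ and $\lambda_a(b)=2/(p+1)$. Again $y_b$ contributes at most $0$.
\item The powers of $y_a$ contribute at most $2n/p\le n$ in total.
\item Each $\xi'_u$ contributes $1-o_u\lambda_a(u)\le0$.
\item Each $\xi_u$ contributes $1-\lambda_a(u)$. This is at most $1$, and is at most $0$ when $u$ has length at least $p$. There are at most $n^p$ shorter words.
\end{itemize}
It follows that $j-\lambda_a(\bN)\le n^p+n=C-1$.
\end{proof}

\section{Coloured configuration spaces}\label{sec:conf}

We now translate Theorem~\ref{thm:algebra} into topology, and extend it to punctured planes. We keep the notation of the previous section.

\subsection{Local systems and juxtaposition}
Let $U$ be the complement of $k\ge0$ points in $\CC$. Let $\Conf_\bN(U)$ be the space of configurations of distinct points of $U$, with $N_a$ unordered points of each colour $a$. Its first homology group is generated by three kinds of loops: half twists of two points of the same colour, full twists of two points of different colours, and loops of one point around a puncture.

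\begin{definition}
A family of rank one local systems $\cL_\bN$ on the spaces $\Conf_\bN(U)$ has \defn{type $\omega$} if a half twist of colour $a$ acts by $-\omega_{aa}$, a full twist of colours $a\neq b$ acts by $\omega_{ab}\omega_{ba}$, and a loop around a puncture acts by a scalar that depends only on the colour and the puncture. For such a family, we put
\[
\sH^j_\bN(U):=H_{N-j}(\Conf_\bN(U),\cL_\bN).
\]
\end{definition}

Placing a second configuration far to the right defines a homotopy class of maps $\Conf_\bN(U)\times\Conf_\bM(\CC)\to\Conf_{\bN+\bM}(U)$. The pullback of $\cL_{\bN+\bM}$ is isomorphic to $\cL_\bN\boxtimes\cL_\bM$, uniquely up to a scalar. We call the resulting product on homology \defn{juxtaposition}.

For $U=\CC$, we have the following theorem of Ellenberg--Tran--Westerland \cite{ETW}; see also Kapranov--Schechtman \cite{KS}.

\begin{theorem}\label{thm:ETW}
There are isomorphisms $\sH^j_\bN(\CC)\cong E^j_\bN$. Under them, juxtaposition agrees with the product of the cobar complex, up to a nonzero scalar in each pair of degrees.
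\end{theorem}

To match this with the reference, let $V$ have basis $(x_a)_{a\in I}$ and braiding $x_a\otimes x_b\mapsto-\omega_{ab}\,x_b\otimes x_a$. The representation $V^{\otimes N}$ of the braid group is the sum of the representations induced from the $\cL_\bN$. The Fox--Neuwirth cells, indexed by compositions of $N$, identify its chain complex with the cobar complex. The dual cells form the Salvetti complex. There the product of two braid groups corresponds to the subcomplex of compositions having a break at a given position, so juxtaposition is concatenation. Other conventions replace the matrix $\omega$ by its inverse or transpose, which affects none of our statements.

\subsection{Punctures}
For a critical colour $a$, we again write $\theta_a$ for juxtaposition with the class $\theta_a\in\sH^{2n/p}_{n\be_a}(\CC)$.

\begin{theorem}\label{thm:topology}
For every family of type $\omega$ on a plane $U$ with $k$ punctures, the following statements hold.
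\begin{enumerate}
\item If $a$ is critical and $j>\lambda_a(\bN)+C$, then the map
\[
\theta_a\colon\sH^{j-2n/p}_{\bN-n\be_a}(U)\to\sH^j_\bN(U)
\]
is bijective.
\item The sum of the dimensions of the groups $\sH^j_\bN(U)$, over all $j$ and all $\bN$ of total size $N$, is at most $2^k(4n)^N$.
\end{enumerate}
\end{theorem}

\begin{proof}
After a translation, we may choose disjoint parallel rays from the punctures to infinity, all contained in the half-plane $\operatorname{Re}z<-1$. Their complement $D$ is homeomorphic to $\CC$.

Let $X_m\subset\Conf_\bN(U)$ be the open set where at most $m$ points lie on the rays. Then $X_m\setminus X_{m-1}$ is a closed submanifold of $X_m$, of real codimension $m$. It has one component for each way of listing the colours along the $k$ rays. Such a component is the product of a contractible space with $\Conf_{\bN-\bM}(D)$, where $\bM$ counts the $m$ points on the rays. Its normal bundle is trivial, and the local system on it has type $\omega$. The Thom isomorphism gives
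\begin{equation}\label{eq:thom}
H_{N-j}(X_m,X_{m-1};\cL_\bN)\cong\bigoplus\sH^j_{\bN-\bM}(\CC),
\end{equation}
with one summand for each component. Note that the index $j$ is the same on both sides.

We may realize juxtaposition by compressing $U$ into the half-plane $\operatorname{Re}z<0$, without moving the points with $\operatorname{Re}z\le-1$, and placing the new points in $\operatorname{Re}z>0$. This preserves the number of points on the rays. So a cycle representing $\theta_a$ defines a filtered chain map, which acts on each summand of \eqref{eq:thom} as a nonzero multiple of $\theta_a$. By Theorems~\ref{thm:algebra} and~\ref{thm:ETW}, the cone on such a summand is acyclic in degrees $j>\lambda_a(\bN-\bM)+C-1$. Since $\lambda_a(\bM)\ge0$, the whole cone is acyclic in degrees $j>\lambda_a(\bN)+C-1$. The exact sequence \eqref{eq:les} for this cone proves (1).

For (2), there are at most $2^{m+k}n^m$ ways to list $m$ colours along the rays. The cobar complex in total degree $N-m$ has dimension at most $(2n)^{N-m}$. Summing over $m$ gives the bound $(N+1)2^k(2n)^N\le2^k(4n)^N$.
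\end{proof}

\section{Exponential sums as traces of Frobenius}\label{sec:traces}

In this section and the next, $q$ is any prime power coprime to $n$. We first treat squarefree moduli, allowing the twists that will be needed in Section~\ref{sec:average}. Fix
\begin{itemize}
\item a monic squarefree $m\in R$ of degree $k$, and put $U=\AF^1\setminus\{m=0\}$;
\item an invertible function $B$ on $U$;
\item a character $\eta$ of $(R/m)^\times$ with $\eta^n=1$.
\end{itemize}
Let $\Conf_N(U)$ be the variety of monic squarefree polynomials of degree $N$ that are coprime to $m$. We study
\[
T(N):=\sum_{c\in\Conf_N(U)(\FF_q)}\eta(c)\,S(B,c),
\]
where $B$ is reduced modulo $c$.

\subsection{The sheaves}
Let $\cL_\psi$ be the Artin--Schreier sheaf, and put $G=H^1_c(\AF^1,\cL_\psi(x^n))$. Recall from \cite[Sommes trig.]{SGA} that the other compactly supported cohomology groups vanish and that $G$ is pure of weight one. Under the action of $\mu_n=\mu_n(\Fbar)$, it is a sum of lines
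\[
G=\bigoplus_{\chi\in I}G_\chi,
\]
where from now on $I$ is the set of nontrivial characters of $\mu_n$. Frobenius permutes these lines, and its orbits on $I$ are the orbits of $\chi\mapsto\chi^q$.

For an invertible function $g$ on a scheme, let $\cK(g)$ be the lisse sheaf associated to the $\mu_n$-torsor $w^n=g$ and the representation $G$. Its fibres are the groups $H^1_c(\AF^1,\cL_\psi(gx^n))$. An $n$th root of a second function $h$ determines an isomorphism $\cK(gh)\cong\cK(g)$.

Let $\pi$ be the projection of the vector bundle over $\Conf_N(U)$ with fibres $R/c$, and put
\[
\cS_N:=R^N\pi_!\,\cL_\psi\bigl(\res(Bx^n/c)\bigr).
\]
If $c$ has roots $z_1,\dots,z_N$, the residue theorem gives
\begin{equation}\label{eq:ai}
\res(Bx^n/c)=\sum_i a_i\,x(z_i)^n,\qquad a_i:=\frac{B(z_i)}{\prod_{i'\ne i}(z_i-z_{i'})}.
\end{equation}
By the K\"unneth formula, the other direct images vanish, and the pullback of $\cS_N$ to the ordered configuration space is $\bigotimes_i\cK(a_i)$. The symmetric group permutes the factors with the Koszul sign, since $G$ has odd degree. Thus $\cS_N$ is lisse and pure of weight $N$, with trace function $(-1)^NS(B,c)$.

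Let $\cL_\eta$ be the multiplicative rank one sheaf with trace function $\eta$ on the torus of units of $R/m$. We have $\cL_\eta^{\otimes n}\cong\CC$. Put
\[
\cF_N:=\cS_N\otimes(c\bmod m)^*\cL_\eta .
\]
Over $\Fbar$, the decomposition of $G$ gives $\cF_N=\bigoplus_\bN\cF_\bN$, where $\cF_\bN$ collects the terms with $N_\chi$ factors of each colour $\chi$. We define
\[
\sH^j_\bN:=H_c^{N+j}(\Conf_N(U),\cF_\bN).
\]
Frobenius preserves this space if $\bN$ is constant on its orbits in $I$. We then call $\bN$ \defn{stable}, and put
\[
\tau(\bN):=\sum_j(-1)^j\tr(F\mid\sH^j_\bN).
\]
The remaining summands are permuted without fixed points. The trace formula and Deligne's bound \cite[Th\'eor\`eme 3.3.1]{WeilII} now give the following.

\begin{lemma}\label{lem:trace}
The sum $T(N)$ is the sum of $\tau(\bN)$ over the stable $\bN$ of total size $N$. The eigenvalues of $F$ on $\sH^j_\bN$ have absolute value at most $q^{N+j/2}$.
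\end{lemma}

\subsection{Comparison with topology}
For a lisse sheaf $\cF$ on a smooth variety $X$, write $H_i(X,\cF)=H^i(X,\cF^\vee)^\vee$. By Poincar\'e duality,
\[
\sH^j_\bN=H_{N-j}(\Conf_N(U),\cF_\bN)(-N).
\]
Let $W$ be the ring of Witt vectors of $\Fbar$, with a chosen embedding in $\CC$. Lift the roots of $m$ and the leading coefficient of $B$ to $W$. This lifts $U$ and $B$.

\begin{proposition}\label{prop:comparison}
There is a generator $\zeta$ of $\mu_n$ such that $\sH^j_\bN\cong\sH^j_\bN(U(\CC))$ for a family of local systems of type $\omega$, where $\omega_{\chi\chi'}=\chi(\zeta)$. In particular, the critical colours are the $p-1$ characters of order $p$.
\end{proposition}

\begin{proof}
Over $\Fbar$, the pullback of $\cF_N$ to the ordered configuration space is a sum of tensor products of Kummer sheaves of order dividing $n$. They are attached to the functions $a_i$, and to the differences between the $z_i$ and the roots of $m$. Hence they lift to $W$, together with the action of the symmetric group.

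The ordered configuration space is the complement of a relative normal crossing divisor in a smooth proper $W$-scheme, obtained by blowing up $(\PP^1)^N$. Our sheaves are tame. So their cohomology over $W$ maps isomorphically to that of the special fibre and to that of the complex fibre \cite[Th.~finitude, Appendice]{SGA}. The same holds after taking invariants under the symmetric group.

Over $\CC$, the sheaf $\cF_\bN$ is the direct image of a rank one local system on $\Conf_\bN(U(\CC))$. Choose $\zeta$ so that the part of colour $\chi$ in $\cK(1/z)$ has monodromy $\chi(\zeta)$ around $z=0$. Under a full twist of $z_i$ and $z_{i'}$, both $1/a_i$ and $1/a_{i'}$ wind once around zero. For colours $\chi,\chi'$, the monodromy is therefore $\chi(\zeta)\chi'(\zeta)$. Under a half twist of two points of colour $\chi$, the product $1/(a_ia_{i'})$ winds once around zero. With the Koszul sign, the monodromy is $-\chi(\zeta)$. The factors $B$ and $\cL_\eta$ contribute only to loops around the punctures, by scalars that are independent of $\bN$.
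\end{proof}

\section{Adding points at infinity}\label{sec:infinity}

Our aim in this section is to construct the operators $\theta_\chi$ over $\FF_q$, and to compute how they commute with Frobenius. A superscript $0$ indicates the untwisted case, in which $U=\AF^1$, $B=1$ and $\eta=1$. Consider the subsheaf
\[
\cM:=\bigoplus_{\chi\in I}\cF^0_{n\be_\chi}\subset\cF^0_n
\]
on $\Conf_n(\AF^1)$, in which all $n$ points have the same colour. It is defined over $\FF_q$. The construction rests on the fact that the diagonal subgroup $\mu_n\subset\mu_n^n$ acts trivially on each $G_\chi^{\otimes n}$.

\subsection{Specialization at infinity}
Put $X=\Conf_N(U)\times\Conf_n(\AF^1)$, and write $(z,v)$ for a point of $X$. Let $\overline\Omega\subset X\times\PP^1$ be the open set of $(z,v,b)$ such that $b\ne0$ and no $b+v_l$ is one of the $z_i$ or a root of $m$. It contains $X\times\{\infty\}$, which we identify with $X$. On $\Omega=\overline\Omega\setminus X$ we have a morphism
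\[
\varphi\colon\Omega\to\Conf_{N+n}(U),\qquad (z,v,b)\mapsto z\cup(b+v).
\]
Let $\cG$ be the direct summand of $\varphi^*\cF_{N+n}$ in which the $n$ new points all have the same colour.

\begin{lemma}\label{lem:extension}
The sheaf $\cG$ extends to a lisse sheaf on $\overline\Omega$ whose restriction to $X$ is $\cF_N\boxtimes\cM$. This identification is defined over $\FF_q$ and respects the colours.
\end{lemma}

\begin{proof}
We work with ordered points; the construction is equivariant for the two symmetric groups. Let $a_i$ and $a^0_l$ be the functions \eqref{eq:ai} for the configurations $z$ and $v$. Let $\beta$ be the leading coefficient of $B$ at infinity. For the combined configuration, these functions become
\[
a_i\cdot(-b)^{-n}\cdot g_i\qquad\text{and}\qquad a_l^0\cdot\beta\,b^{\deg B-N}\cdot g_l'
\]
at the old and new points, respectively. Here $g_i$ and $g'_l$ are invertible on $\overline\Omega$ and equal to $1$ on $X$.

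We remove the factor $(-b)^{-n}$ using its $n$th root $(-b)^{-1}$. The factor $\beta b^{\deg B-N}$ is common to all the new points. Locally we may remove it by choosing one $n$th root for all of them. On $\cG$ the result does not depend on this choice, because the diagonal $\mu_n$ acts trivially on $G_\chi^{\otimes n}$. Finally, the polynomial of the combined configuration is $c\cdot(-b)^n\cdot h$, where $c$ has roots $z$ and
\[
h=\prod_l\bigl(1+(v_l-t)/b\bigr).
\]
Modulo $m$, the factor $h$ is invertible on $\overline\Omega$ and equal to $1$ on $X$. The factor $(-b)^n$ has no effect, since $\cL_\eta$ is multiplicative and $\cL_\eta^{\otimes n}$ is trivial.

We have thus identified $\cG$ with the corresponding summand of
\[
\bigotimes_i\cK(a_ig_i)\otimes\bigotimes_l\cK(a^0_lg'_l)\otimes(ch\bmod m)^*\cL_\eta .
\]
This sheaf is lisse on $\overline\Omega$, and the summand has the stated restriction to $X$.
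\end{proof}

Let $[b^{-1}]\in H^1(\Omega,\CC(1))$ be the Kummer class of $b^{-1}$. Using the residue along the smooth divisor $X\subset\overline\Omega$, define the \defn{regularized pullback}
\[
\reg\colon H^i(\Omega,\cG^\vee)\to H^i\bigl(X,(\cF_N\boxtimes\cM)^\vee\bigr),\qquad \alpha\mapsto\Res_X\bigl([b^{-1}]\cup\alpha\bigr).
\]
It is specialization at the tangential basepoint at $\infty$ determined by the coordinate $b^{-1}$. Dualizing $\reg\circ\varphi^*$ and applying the K\"unneth formula, we obtain products
\begin{equation}\label{eq:product}
\sH^j_\bN\otimes\sH^{0,j'}_{n\be_\chi}\to\sH^{j+j'}_{\bN+n\be_\chi},\qquad x\otimes\theta\mapsto x\cdot\theta,
\end{equation}
where $\sH^{0,j'}_{n\be_\chi}$ denotes the untwisted group in degree $j'$.

\begin{proposition}\label{prop:product}
The products \eqref{eq:product} satisfy $F(x\cdot\theta)=Fx\cdot F\theta$. Under the comparison of Proposition~\ref{prop:comparison}, they are given by juxtaposition.
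\end{proposition}

\begin{proof}
The first statement holds because every step of the construction is defined over $\FF_q$. The construction also makes sense over $W$, and commutes with restriction to the special and complex fibres. It therefore remains to identify it over $\CC$.

Let $Z\subset X(\CC)$ be compact. For large $\rho$, the set $Z\times\{\rho\le|b|\le\infty\}$ lies in $\overline\Omega(\CC)$, and the extended sheaf on it is pulled back from $Z$. On $Z\times\{|b|=\rho\}$, a class $\alpha$ can be written as $\alpha_0+[b^{-1}]\cup\alpha_1$, with $\alpha_0,\alpha_1$ pulled back from $Z$. Then $\reg\alpha$ restricts to $\alpha_0$, which is also the restriction of $\alpha$ to $b=\rho$. The dual map thus sends a cycle in $Z$ to its image under $(z,v)\mapsto z\cup(\rho+v)$.
\end{proof}

\subsection{Commutativity}
For a critical colour $\chi$, let $Y_\chi=\sH^{0,2n/p}_{n\be_\chi}$. By Example~\ref{ex:one}, this is a line.

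\begin{lemma}\label{lem:commute}
For $\theta\in Y_\chi$ and $\theta'\in Y_{\chi'}$, we have $(x\cdot\theta)\cdot\theta'=(x\cdot\theta')\cdot\theta$.
\end{lemma}

\begin{proof}
We argue over $\CC$, with the configurations $z,v,v'$ confined to compact sets. Consider $z\cup(b+v)\cup(b'+v')$, where $|b|$, $|b'|$ and $|b-b'|$ are all large. The set of such pairs $(b,b')$ is connected.

We repeat the computation of Lemma~\ref{lem:extension}, for the summand in which each of the two clusters has a single colour. At an old point, $a_i$ is multiplied by $(bb')^{-n}$ and by a function close to $1$. In each cluster, $a^0_l$ is multiplied by a factor common to that cluster and by a function close to $1$. The polynomial $c$ is multiplied modulo $m$ by $(bb')^n$ and by a unit close to $1$. We use the root $(bb')^{-1}$, any root of each common factor, and the principal roots of the functions close to $1$. This identifies the summand with the pullback of $\cF_N\boxtimes\cM\boxtimes\cM$ over the whole parameter space.

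The identification does not depend on the roots chosen for the common factors. Hence it agrees with two successive applications of Lemma~\ref{lem:extension}, in the appropriate order, on each of the regions $|b|\ll|b'|$ and $|b'|\ll|b|$. A path between these regions shows that the two products agree up to the sign for exchanging the clusters. The fibres $G^{\otimes n}$ contribute $(-1)^{n^2}$. The two cycles have degree $n-2n/p$, so they also contribute $(-1)^{n^2}$. The total sign is $+1$.
\end{proof}

\subsection{The Frobenius eigenvalue}
Let $f$ be the order of $q$ modulo $p$. Frobenius permutes the critical colours in $r=(p-1)/f$ orbits of size $f$. Put
\[
\kappa:=q^{(1+1/p)nf}.
\]

\begin{lemma}\label{lem:eigenvalue}
For every critical $\chi$, the operator $F^f$ acts on $Y_\chi$ by $\kappa$.
\end{lemma}

\begin{proof}
Let $Q=q^{fs}$ with $s\ge1$, and work over $\FF_Q$ with the additive character $\psi\circ\operatorname{Tr}$. Decompose the direct image under $x\mapsto x^n$ into Kummer sheaves. This shows that $\cF^0_{n\be_\chi}$ has trace function $(-1)^ng(c)$, where
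\[
g(c):=\sum_{y\bmod c}\tilde\chi\bigl(\mathrm{N}_c(y)\bigr)\,e(y/c).
\]
Here $\tilde\chi$ is a character of $\FF_Q^\times$ of order $p$, extended by zero, and $\mathrm{N}_c(y)$ is the product of the values of $y$ at the roots of $c$.

The same formula defines $g(c)$ for every monic $c$. It vanishes unless $c$ is squarefree, because the first factor depends only on $y$ modulo the radical of $c$. We may therefore sum over all monic $c$ of degree $n$.

Write $y=\nu y_0$ with $\nu\in\FF_Q^\times$ and $y_0$ monic of degree $d<n$. Then $\mathrm{N}_c(y)=\nu^n(-1)^{nd}\mathrm{N}_{y_0}(c)$, so $\tilde\chi(\mathrm{N}_c(y))=\tilde\chi(\mathrm{N}_{y_0}(c))$. As a function of $c$, this is a Dirichlet character modulo $y_0$. It is principal exactly when $y_0=h^p$ for some monic $h$. Its sum over $c$ is then $Q^n\Phi(h)/|h|$, where $\Phi$ is Euler's function, and otherwise the sum is zero.

In the principal case we have $d\le n-p\le n-2$, so $e(y/c)=1$. The sum of $\Phi(h)/|h|$ over monic $h$ of degree $i$ is $1$ for $i=0$, and $Q^i-Q^{i-1}$ for $i\ge1$. Summing over $i<n/p$ and over $\nu$ gives
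\begin{equation}\label{eq:gauss}
\sum_{\deg c=n}g(c)=Q^{n+n/p}-Q^{n+n/p-1}.
\end{equation}

On the other hand, the untwisted cohomology in degree $n\be_\chi$ consists of the line $Y_\chi$ in the even degree $2n/p$ and one line in odd degree. If $F^f$ acts on them by $\alpha$ and $\alpha'$, then \eqref{eq:gauss} equals $\alpha^s-\alpha'^s$. Since this holds for every $s$, we get $\alpha=q^{f(n+n/p)}$.
\end{proof}

\begin{remark}\label{rem:sharp}
The computation leading to \eqref{eq:gauss} works with $n$ replaced by any positive multiple $N$ of $p$. It gives $\sum_{\deg c=N}g(c)=(1-Q^{-1})\,Q^{(1+1/p)N}$. Thus, when $q\equiv1\pmod p$, each critical colour on its own contributes a term of exactly the size appearing in Theorem~\ref{thm:main}.
\end{remark}

For an orbit $O$ of critical colours, put $\be_O=\sum_{\chi\in O}\be_\chi$. If $\bN$ is stable, let $N_O$ be the common value of $N_\chi$ for $\chi\in O$. We call $j-2N/p$ the \defn{excess} of $\sH^j_\bN$. Multiplication by an element of $Y_\chi$ preserves the excess.

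\begin{corollary}\label{cor:operator}
For every orbit $O$ of critical colours and every stable $\bN$, there are maps
\[
\theta_O\colon\sH^{j-2nf/p}_{\bN-n\be_O}\to\sH^j_\bN\qquad\text{with}\qquad F\theta_O=\kappa\,\theta_OF,
\]
which are bijective whenever the excess is greater than $C-\gamma(N'+N_O)$.
\end{corollary}

\begin{proof}
Choose $\chi\in O$ and a generator $\theta$ of $Y_\chi$. Let $\theta_O$ be successive multiplication by $\theta,F\theta,\dots,F^{f-1}\theta$. By Proposition~\ref{prop:product} and Lemmas~\ref{lem:commute} and~\ref{lem:eigenvalue}, we have $F\theta_O=\kappa\theta_OF$.

Each of the $f$ steps adds points of one colour in $O$. Its target has $N_O$ points of that colour and $N'$ points of non-critical colours. In view of \eqref{eq:lambda}, Theorem~\ref{thm:topology}(1) shows that each step is bijective in the stated range.
\end{proof}

\section{Averaging over the modulus}\label{sec:average}

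We now deduce an approximate recurrence for the sums $T(N)$, and use it to prove Theorem~\ref{thm:main}.

\subsection{Squarefree moduli}
We keep the data $m,B,\eta$ of Section~\ref{sec:traces}, with $k=\deg m$. Put
\[
\delta_0:=\frac{\gamma}{2(p-1)}=\frac1{p(p^2-1)}.
\]

\begin{proposition}\label{prop:recurrence}
The coefficient of $u^N$ in $(1-\kappa u^{nf})^r\sum_MT(M)u^M$ has absolute value at most
\[
2^{r+k}(4n)^N\,q^{(1+1/p-\delta_0)N+C/2}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:trace}, the coefficient is the sum, over the stable $\bN$ of total size $N$, of
\begin{equation}\label{eq:difference}
\sum_{\mathcal O}(-\kappa)^{|\mathcal O|}\,\tau\Bigl(\bN-n\sum_{O\in\mathcal O}\be_O\Bigr).
\end{equation}
Here $\mathcal O$ runs over the $2^r$ sets of orbits of critical colours.

Fix $\bN$, and choose an orbit $O$ for which $N_O$ is largest. Since there are $p-1$ critical colours, we have
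\[
N'+N_O\ge\frac{N}{p-1}.
\]
Pair each set $\mathcal O$ not containing $O$ with $\mathcal O\cup\{O\}$. Subtracting multiples of $\be_{O'}$ for other critical orbits $O'$ changes neither $N'$ nor $N_O$. Hence Corollary~\ref{cor:operator} applies to every pair. It shows that the contributions to \eqref{eq:difference} of all groups of excess greater than $C-2\delta_0N$ cancel.

By Lemma~\ref{lem:trace}, an eigenvalue of $F$ on a group with $M$ points and excess $x$ has absolute value at most $q^{(1+1/p)M+x/2}$. In the term indexed by $\mathcal O$ we have $M=N-nf|\mathcal O|$. After multiplication by $\kappa^{|\mathcal O|}$, every remaining eigenvalue therefore has absolute value at most $q^{(1+1/p-\delta_0)N+C/2}$. By Theorem~\ref{thm:topology}(2), the number of these eigenvalues, summed over $\bN$ and $\mathcal O$, is at most $2^{r+k}(4n)^N$.
\end{proof}

\subsection{Arbitrary moduli}
It remains to include the moduli that have a repeated factor, or a factor in common with $A$.

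\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal D$ be the set of monic $d$ such that every prime factor of $d$ not dividing $A$ occurs with exponent at least two. Every monic $c$ factors uniquely as $c=c_0d$, with $d\in\mathcal D$ and $c_0$ squarefree and coprime to $Ad$. The Chinese remainder theorem gives
\begin{equation}\label{eq:crt}
S(A,c_0d)=S(A/d,c_0)\,S(A/c_0,d).
\end{equation}

We first bound the second factor. Let $\varpi$ be a prime, let $A'$ be a unit modulo $\varpi$, and let $v\ge2$. The substitution $x\mapsto x+\varpi^{v-1}y$ shows that the units $x$ contribute zero to $S(A',\varpi^v)$, since $n$ is invertible in $\FF_q$. Hence $|S(A',\varpi^v)|\le|\varpi|^{v-1}$. Using the trivial bound at the primes dividing $A$, we get
\[
|S(A/c_0,d)|\le M(d):=|d|\prod_{\varpi\mid d,\ \varpi\nmid A}|\varpi|^{-1}.
\]

As a function of $c_0\in(R/d)^\times$, this factor is invariant under multiplication by $n$th powers. We may thus write it as $\sum_\eta s(d,\eta)\eta(c_0)$, where $\eta^n=1$ and $|s(d,\eta)|\le M(d)$. Since $n$ is prime to $q$, these characters factor through the radical of $d$, and there are at most $n^{\deg d}$ of them.

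Let $Z_{d,\eta}(u)$ be the series $\sum_NT(N)u^N$ formed with the character $\eta$, the function $B=A/d$, and the monic radical $m$ of $Ad$. Then \eqref{eq:crt} gives an identity of formal power series
\begin{equation}\label{eq:assemble}
\sum_NT_A(N)u^N=\sum_{d\in\mathcal D}\sum_\eta s(d,\eta)\,u^{\deg d}\,Z_{d,\eta}(u).
\end{equation}

Put $\sigma=1+1/p-1/p^3$. For a power series $H=\sum h_Nu^N$, write $\|H\|=\sum|h_N|q^{-\sigma N}$. We have $\delta_0-p^{-3}>p^{-5}$ and $q^{1/p^5}\ge8n$. So Proposition~\ref{prop:recurrence} gives
\[
\bigl\|(1-\kappa u^{nf})^rZ_{d,\eta}\bigr\|\le2^{r+\deg A+\deg d}\,q^{C/2}\sum_{N\ge0}2^{-N}.
\]
Moreover $(2n)^{\deg d}\le|d|^{1/p^5}$. Put $\sigma'=\sigma-p^{-5}$, which is greater than $1$. From \eqref{eq:assemble} we obtain
\[
\Bigl\|(1-\kappa u^{nf})^r\sum_NT_A(N)u^N\Bigr\|\ll\sum_{d\in\mathcal D}M(d)\,|d|^{-\sigma'}.
\]
The right-hand side is an Euler product. At each of the finitely many primes dividing $A$, the factor is a convergent geometric series. At the other primes it is
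\[
1+\sum_{v\ge2}|\varpi|^{v-1-v\sigma'}=1+O\bigl(|\varpi|^{1-2\sigma'}\bigr).
\]
Since $1-2\sigma'<-1$, the product converges.

It follows that $\sum_NT_A(N)u^N$ is meromorphic in the disc $|u|<q^{-\sigma}$ and continuous up to its boundary circle. Its poles have order at most $r$, and lie among the points where $(q^{1+1/p}u)^{nf}=1$. The principal parts contribute $P_{N\bmod nf}(N)\,q^{(1+1/p)N}$ to the $N$th coefficient, with polynomials $P_i$ of degree less than $r$. By Cauchy's estimate, the remainder contributes $O(q^{\sigma N})$.
\end{proof}

\end{document}
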